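\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xns}{X_{\mathrm{ns}}^{+}}
\newcommand{\Nns}{N_{\mathrm{ns}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Gal}{Gal}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{corollary*}{Corollary}

\begin{document}

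\title[Non-split Cartan modular curves of level $p^2$]{The points of small degree on the non-split Cartan modular curves of level $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every large prime $p$, the non-CM points of degree at most $p^{1/60}$ on $\Xns(p^2)$, over all number fields together, lie in at most one isogeny class up to Galois conjugation. At prime level the same holds for the points of degree at most $d \le p^{1/60}$ and height at least $d^{24}p^{3/2+\eps}$. Both results come from an asymptotic formula, valid in almost every Hecke eigenspace, for the N\'eron--Tate pairing of two algebraic points of $\Xns(p)$. By this formula non-isogenous points of large height are almost orthogonal, while their traces to $\Q$ are parallel in every eigenspace of rank one. We do not show that the one remaining class is empty.
\end{abstract}

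\maketitle

\section{Introduction}

Let $E$ be a non-CM elliptic curve over a number field. Serre \cite{Serre} proved that its mod $p$ Galois image contains $\SL_2(\F_p)$ once $p$ is large, and asked for a bound on $p$ independent of $E$. Let $\Nns(m) \subset \GL_2(\Z/m)$ denote the normalizer of a non-split Cartan subgroup and $\Xns(m)$ its modular curve. Over $\Q$ an image inside $\Nns(p)$ is the last case of his question \cite{BPR}. In that case, for $p > 7$, the $p$-adic image is the full preimage of some $\Nns(p^n)$ \cite[Theorem~1.1]{BFL}, and $n \ge 2$ exactly when $E$ gives a rational point of $\Xns(p^2)$.

Furio and Lombardo \cite[Theorem~1.4]{FL} and Jaswal \cite[Theorem~1.1]{Jaswal} show that $\Xns(49)$ and $\Xns(121)$ have only CM rational points, as Rouse, Sutherland and Zureick-Brown had conjectured \cite{RSZB}. The prime levels $13$, $17$ and $23$ are settled in \cite{BDMTV1,BDMTV2,HLLMP}. Each of these results concerns one curve over one field. For general $p$, Dogra and Le Fourn \cite{DLF} bound $\#\Xns(p)(\Q)$ by a power of $p$. We treat all large $p$ and all fields of small degree at once.

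Call two non-cuspidal algebraic points, on the same modular curve or on different ones, \emph{equivalent} if the elliptic curve of one is isogenous over $\bar\Q$ to a Galois conjugate of the elliptic curve of the other. A non-CM point is always taken to be non-cuspidal.

\begin{theorem}\label{thm:main}
There is an absolute constant $p_0$ such that, for every prime $p \ge p_0$, any two non-CM points of degree at most $p^{1/60}$ on $\Xns(p^2)$ are equivalent. This remains true for the union of the curves $\Xns(pq)$ over all primes $q \ge p$.
\end{theorem}

In terms of Galois images, this reads as follows.

\begin{corollary*}
Let $p \ge p_0$. Consider the non-CM elliptic curves, over all number fields of degree at most $p^{1/60}$, whose mod $p$ image lies in $\Nns(p)$. Outside one geometric isogeny class and its conjugates, none of them has mod $p^2$ image in $\Nns(p^2)$, and none has mod $q$ image in $\Nns(q)$ for a prime $q > p$.
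\end{corollary*}

Theorem~\ref{thm:main} is deduced from a height bound at prime level. Put $X := \Xns(p)$, and let $h(P)$ be the absolute logarithmic Weil height of $j(P)$.

\begin{theorem}\label{thm:prime}
Let $\eps > 0$, let $p$ be large in terms of $\eps$, and let $1 \le d \le p^{1/60}$. Any two non-CM points of $X$ of degree at most $d$ and height at least $d^{24}p^{3/2+\eps}$ are equivalent.
\end{theorem}

These theorems fall short of Serre's uniformity in two ways. One class may remain at each $p$, and at prime level we say nothing about points of height below $p^{3/2}$. \c{T}urca\c{s} \cite[Theorem~1.3]{Turcas} deduces uniformity in each degree from the Bombieri--Lang conjecture. He also reports \cite[\S 1.4]{Turcas} that Alp\"oge has announced proofs of Vojta's conjecture and of uniformity for $p \gg d^4$, so far with the statements only. That would show that the class in Theorem~\ref{thm:main} is empty. We use no conjecture and no announced result.

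\subsection*{The obstacle}
Every newform in the Jacobian of $X$ has root number $-1$, so no quotient of rank zero is expected. This rules out Mazur's method, and also the height bounds of Parent \cite{Parent}. Quadratic Chabauty works over one field at a time. The isogeny theorem shows that a non-CM point of degree $d$ on $\Xns(p^2)$ has height $\gg p^2/d$. To compare an upper bound with this, as Bilu, Parent and Rebolledo do in the split case, we need an argument that already applies at heights smaller than the genus of $X$. The explicit form of Vojta's inequality in \cite{YYZ} starts at a much higher power of the genus.

\subsection*{The idea}
If $L'(f,1) \ne 0$, the $f$-eigenspace of the Mordell--Weil group over $\Q$ is a line. This is what makes quadratic Chabauty work in \cite{DLF,Jaswal}. We use it with real heights: the traces of any two algebraic points are parallel in that eigenspace. The inequalities of Mumford \cite{Mumford} and Vojta \cite{Vojta} forbid large points from being nearly parallel in the whole Jacobian. Real Hecke operators can change the sign in each eigenspace separately, so a version of these inequalities that allows a Hecke operator gives a contradiction. For Mumford's inequality combined with automorphisms, see \cite{GP}.

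\subsection*{The height formula}
Let $\cF$ be the set of newforms of weight $2$, level $p^2$ and trivial character that are not quadratic twists of forms of level $p$. Let $\cF^\pm$ be the subset with Fricke eigenvalue $\pm 1$. By Chen \cite{Chen}, each $f \in \cF^+$ occurs once in the Jacobian of $X$, and no $f \in \cF^-$ occurs. For $P \in X(\bar\Q)$ let $P_f$ be the $f$-component of $P - (\text{a cusp})$ in $\operatorname{Jac}(X)(\bar\Q) \otimes \R$. It is independent of the cusp by the Manin--Drinfeld theorem. Normalize the N\'eron--Tate pairing as minus the absolute Arakelov intersection pairing, and put
\[
e_f(P,Q) := \frac{p(p-1)}{4} \cdot \frac{\langle P_f, Q_f \rangle}{\sqrt{h(P)h(Q)}} .
\]

For non-CM points $P, Q$, a cyclic isogeny between their elliptic curves is unique up to sign if it exists. Let $n(P,Q)$ be its degree, or $\infty$ if there is none. We call $P$ and $Q$ \emph{linked} if it exists, has degree prime to $p$, and respects the Cartan structures. Put $\psi(n) := n \prod_{\ell \mid n}(1 + 1/\ell)$ and $b_f(n) := \sum_{k^2 \mid n} \mu(k)\, a_f(n/k^2)$, the degree and the eigenvalue of the correspondence of cyclic $n$-isogenies. Set $e_f^0(P,Q) := b_f(n)/\psi(n)$ if $P, Q$ are linked and $n = n(P,Q)$, and $e_f^0(P,Q) := 0$ otherwise.

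\begin{theorem}\label{thm:formula}
Let $p^{3/2} \le w \le p^2$, and let $P, Q \in X(\bar\Q)$ be non-CM points of height at least $w$, with $n(P,Q)$ infinite or prime to $p$. Then
\[
\Bigl( \frac{1}{p^2} \sum_{f \in \cF^+} \bigl(e_f(P,Q) - e_f^0(P,Q)\bigr)^2 \Bigr)^{1/2} \ll_\eps p^{1/2+\eps}\, w^{-1/3}.
\]
\end{theorem}

There is no condition here on the degrees of $P$ and $Q$ or on the ratio of their heights, and $P = Q$ is allowed.

\subsection*{The proof of Theorem~\ref{thm:main}}
\begin{enumerate}
\item[(1)] We lift $(P,Q)$ to a set $\Sigma$ of about $2p^4$ points on $Y \times Y$, where $Y$ has full projective level $p$. Given a divisor of small height through $\Sigma$, we apply the Hodge index theorem on each of its components. This compares the Hecke-twisted pairing at a point of $\Sigma$ with its degree on a component through that point (Proposition~\ref{prop:inequality}).
\item[(2)] The error is large only for components whose class in the Hecke algebra is large. Such components are Hecke curves (Proposition~\ref{prop:negative}). We cancel the worst of them with the forms of $\cF^-$, which occur on $Y$ but not on $X$ (Lemma~\ref{lem:cancel}).
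\item[(3)] If $n(P,Q)$ is small, the divisor comes from the modular polynomial. Otherwise it comes from the box principle. This proves Theorem~\ref{thm:formula} (Section~\ref{sec:two}).
\item[(4)] A twisted first moment of $L'(f,1)$ gives enough eigenspaces of rank one for Theorem~\ref{thm:prime}, and the isogeny theorem then gives Theorem~\ref{thm:main} (Section~\ref{sec:rank}).
\end{enumerate}

Throughout, $p$ is large and $\eps$ is an arbitrarily small positive number that may change from line to line. Implied constants depend only on $\eps$. We use Siegel's theorem in \eqref{eq:norms}, so the proof does not give a value for $p_0$.

\section{Forms and correspondences}\label{sec:forms}

Let $Y/\Q$ be the complete modular curve of elliptic curves with a basis of the $p$-torsion up to scalars. Over $\bar\Q$ it consists of two copies of $X(p)$, each of genus $\mathfrak g$. The group $G := \PGL_2(\F_p)$, of order $D := p^3 - p$, acts on $Y$ over $\Q$, with quotient map $j$. We have $X = H \backslash Y$, where $H$ is dihedral of order $2(p+1)$. Put $J := \operatorname{Pic}^0(Y)$.

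We use the following standard facts. There is an orthogonal decomposition
\[
H^0(Y_\C, \Omega^1) = \bigoplus_f V_f
\]
over the newforms $f$ of weight $2$, trivial character and level $p$ or $p^2$. For $p \nmid n$, the operator $T_n$ acts on $V_f$ by $a_f(n) =: \sqrt n\, \lambda_f(n)$, and $\lambda_f(n) \ll n^\eps$. Each $V_f$ is an irreducible representation of $G$ of dimension $p-1$, $p$ or $p+1$. Its character $\chi_f$ is real, and $|\chi_f(g)| \le 2$ for $g \ne 1$. A subgroup $U \subset G$ of order $p$ has at most two independent invariants in $V_f$, and each non-trivial character of $U$ occurs once. The $H^1$ of a $G$-cover of the thrice-punctured line is a quotient of $\C[G]^2$, so an irreducible representation of dimension $r$ is isomorphic to at most $2r$ of the $V_f$.

A \emph{multiplier} is a family $t = (t_f)$ of real numbers. We view it as an element of the real Hecke algebra in $\operatorname{End}(J) \otimes \R$. Put
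\[
(t,t') := \frac{1}{D} \sum_f \dim V_f \cdot t_f t'_f, \qquad \|t\|^2 := (t,t) \asymp p^{-2} \sum_f t_f^2 .
\]
As $2\mathfrak g \le D$, we have $\|t\| \le \max |t_f|$.

\subsection*{The class of a curve}
By a \emph{curve} we mean an irreducible curve $C \subset (Y \times Y)_{\bar\Q}$. Let $m_1, m_2$ be the degrees of its two projections, and let $S_C := \pr_{2*} \pr_1^* \in \operatorname{End} J_{\bar\Q}$. Define the multiplier $s(C)$ by
\[
\Tr(t S_C \mid H_1(J, \R)) = 2D\, (t, s(C)) \quad \text{for all } t.
\]
Thus $\dim V_f \cdot s_f(C)$ is the real part of the trace of $S_C$ compressed to $V_f$. By Cauchy--Schwarz, $S_C$ has operator norm at most $\sqrt{m_1m_2}$ on differentials, so
\begin{equation}\label{eq:trivial}
\|s(C)\| \le \sqrt{m_1 m_2}.
\end{equation}
The \emph{conjugates} of $C$ are its images under $\Gal(\bar\Q/\Q) \times G$, with $G$ acting diagonally.

\begin{lemma}\label{lem:average}
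The average of $S_{C'}$ over the conjugates $C'$ of $C$ is $s(C)$.
\end{lemma}

\begin{proof}
The average is defined over $\Q$, so it commutes with the $T_n$ by the Eichler--Shimura relation. It also commutes with $G$. Hence it is a scalar on each $V_f$, and the scalar is real because $V_f$ is defined over $\R$. Finally, $\Tr(T_n S_{C'} \mid H_1)$ is the same for all $C'$.
\end{proof}

A \emph{Hecke curve of degree $n$} is a translate under $G \times G$ of the curve parametrized by $(\tau, n\tau)$. For $p \nmid n$ and $g \in G$, let $\Gamma_{n,g}$ be the closure of the set of pairs $(x, gx')$ with $x'$ obtained from $x$ by a cyclic $n$-isogeny. It has two geometric components, which are conjugate, and every Hecke curve of degree $n$ arises in this way. For such a component $C$,
\begin{equation}\label{eq:hecke}
m_1 = m_2 = \psi(n), \qquad s_f(C) = \frac{b_f(n)\, \chi_f(g)}{2 \dim V_f}.
\end{equation}
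If $p \mid n$, the curve $(\tau, n\tau)$ is stable under $(\tau, \tau') \mapsto (\tau + 1, \tau')$. So for a Hecke curve $C$ of degree $n$, the map $S_C$ factors through the invariants of a subgroup of order $p$. We conclude that
\begin{equation}\label{eq:hecke-small}
\|s(C)\| \ll p^{-1} \sqrt{m_1 m_2} \quad \text{for every Hecke curve $C$ that lies in no $\Gamma_{n,1}$.}
\end{equation}

\subsection*{Averages over newforms}
Let $\|f\|$ be the Petersson norm on $\Gamma_0(p^2)$, and put $\varpi_f := 1/(2\pi\|f\|^2)$. The standard bounds for $L(1, \operatorname{Sym}^2 f)$ (see \cite{HL}, with Siegel's theorem for dihedral $f$) give
\begin{equation}\label{eq:norms}
p^{-2-\eps} \ll \varpi_f \ll p^{-2+\eps}.
\end{equation}
The large sieve \cite[Theorem~1]{DFI} says that $\sum_{f \in \cF} \varpi_f |\sum_{n \le p^2} c_n \lambda_f(n)|^2 \ll p^\eps \sum |c_n|^2$. By duality and \eqref{eq:norms}, for $t$ supported on $\cF$,
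\begin{equation}\label{eq:sieve}
\sum_{n \le p^2,\ p \nmid n} (t, \lambda(n))^2 \ll p^\eps \|t\|^2, \qquad \sum_{n \le p^2,\ p \nmid n} \frac{(t, b(n))^2}{n} \ll p^\eps \|t\|^2 .
\end{equation}
The second bound follows from the first because $b_f(n)/\sqrt n = \sum_{k^2 \mid n} \mu(k) \lambda_f(n/k^2)/k$.

\begin{lemma}\label{lem:petersson}
For $m, n$ prime to $p$ and either sign,
\[
\sum_{f \in \cF^\pm} \varpi_f \lambda_f(m) \lambda_f(n) = \delta_{mn} + O\bigl((mnp)^\eps (p^{-1} + p^{-2}\sqrt{mn})\bigr).
\]
\end{lemma}

\begin{proof}
By \cite[Proposition~3]{LeFourn}, the corresponding sum over an orthogonal basis of the whole Fricke eigenspace in $S_2(\Gamma_0(p^2))$ is
\[
\delta_{mn} - 2\pi \sum_{p^2 \mid c} \frac{S(m,n;c)}{c} J_1\Bigl(\frac{4\pi\sqrt{mn}}{c}\Bigr) \mp 2\pi \sum_{p \nmid c} \frac{S(m, np^{-2};c)}{cp} J_1\Bigl(\frac{4\pi\sqrt{mn}}{cp}\Bigr).
\]
By Weil's bound and $|J_1(x)| \le x$, both series are $O((mnp)^\eps p^{-2}\sqrt{mn})$. We can complete $\cF^\pm$ to a basis with $O(p)$ forms. These are twists of newforms $f_0$ of level $p$, and oldforms $f_0(\tau) \pm p f_0(p\tau)$, whose squared norm is $\asymp p$ times that of $f_0$ on $\Gamma_0(p)$. Each has weight $O(p^{-2+\eps})$, so together they contribute $O((mnp)^\eps p^{-1})$.
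\end{proof}

\begin{lemma}\label{lem:cancel}
Fix $\kappa > 0$, and let $p$ be large in terms of $\kappa$. Let $\mathcal V$ be a set of positive integers prime to $p$ with $\sum_{n \in \mathcal V} n \le p^{2-\kappa}$. For every $t$ supported on $\cF^+$ there is $t'$ supported on $\cF^-$ such that $\|t'\| \ll p^\eps \|t\|$ and $(t + t', \lambda(n)) = 0$ for all $n \in \mathcal V$.
\end{lemma}

\begin{proof}
We have $\#\mathcal V \le 2p^{1-\kappa/2}$. Let $M$ be the matrix $(\sum_{f \in \cF^-} \varpi_f \lambda_f(m)\lambda_f(n))_{m,n \in \mathcal V}$. By Lemma~\ref{lem:petersson}, $M - 1$ has operator norm $\ll p^\eps (p^{-1}\#\mathcal V + p^{-2} \sum_{\mathcal V} n)$, which is less than $\frac12$. So we can solve $(Mc)_n = -(t, \lambda(n))$ for $n \in \mathcal V$, and $\sum c_n^2 \ll p^\eps \|t\|^2$ by \eqref{eq:sieve}. For $f \in \cF^-$ put
\[
t'_f := \frac{D \varpi_f}{\dim V_f} \sum_{n \in \mathcal V} c_n \lambda_f(n).
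\]
Then $(t', \lambda(n)) = (Mc)_n$, and $\|t'\|^2 \ll p^\eps \sum c_n (Mc)_n$ by \eqref{eq:norms}.
\end{proof}

\subsection*{Mass near the cusps}
Write $|\omega|^2 := \frac{i}{2}\, \omega \wedge \bar\omega$. By Schur's lemma there is $\nu_f \ge 0$ such that $\int_Y \log^+|j|\, |\omega|^2 = \nu_f \int_Y |\omega|^2$ for all $\omega \in V_f$.

\begin{lemma}\label{lem:nu}
For $f \in \cF$ we have $\nu_f \ll p^\eps$.
\end{lemma}

\begin{proof}
At the cusp $\infty$ write $\omega = \sum_{m \ge 1} c_m(\omega) e^{2\pi i m\tau/p}\, d\tau/p$, and let $U$ be the stabilizer of this cusp. The quotient of $Y$ by the diagonal torus is $X_0(p^2)$. The pull-back $\omega_0 = f(\tau/p)\, d\tau/p$ has squared norm $(p-1)\|f\|^2$. It has no $U$-invariant component, since $a_f(m) = 0$ for $p \mid m$. The torus permutes its other $p - 1$ components under $U$ transitively, so each has norm $\|f\|$. Hence, for $p \nmid m$, the functional $c_m$ on $V_f$ has squared norm $a_f(m)^2/\|f\|^2$.

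Now sum the defining identity over an orthonormal basis of $V_f$. We have $\log^+|j| \ll \operatorname{Im}\tau$ on the $D/p$ translates of the region $\operatorname{Im}\tau \ge 1$, and $\log^+|j| \ll 1$ elsewhere. On that region the terms with different $m$ are orthogonal. For $m \ge p$ the weight $\operatorname{Im}\tau$ changes the integral by a bounded factor. For $m < p$ the weighted integral is $O(|c_m|^2 p/m^2)$. Therefore
\[
\dim V_f \cdot \nu_f \ll \dim V_f + D \varpi_f \sum_{m < p} \frac{a_f(m)^2}{m^2} \ll p^{1+\eps}. \qedhere
\]
\end{proof}

\section{Negative curves}\label{sec:negative}

The next proposition gains a factor of about $p^3$ over the square of \eqref{eq:trivial}. A curve with a large class has negative self-intersection, and we show that it then commutes with a Hecke correspondence as a cycle. Edixhoven \cite{Edixhoven} recognizes Hecke curves by a related stability property, and commutation with Hecke correspondences is also the main tool for automorphisms of modular curves \cite{DLM}.

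\begin{proposition}\label{prop:negative}
If $C$ is not a Hecke curve, then $\|s(C)\|^2 \ll p^{-3} (\log p)^8\, m_1 m_2$.
\end{proposition}

\begin{proof}
Write $s := s(C)$. We may assume that $m_1 m_2 > 0$ and $D\|s\|^2 \ge 2m_1m_2$. On a product of two connected curves, divisors with degrees $m_i, m_i'$ and classes $S, S'$ have intersection number
\begin{equation}\label{eq:weil}
m_1 m_2' + m_2 m_1' - \Tr(S^\dagger S' \mid H_1).
\end{equation}
Adjunction and Riemann--Hurwitz give $C^2 \ge -(2\mathfrak g - 2)\min(m_1, m_2)$. Since $s$ is an orthogonal projection of $S_C$, it follows that $D\|s\|^2 \le m_1m_2 + \mathfrak g \min(m_1,m_2)$. Hence $m_1, m_2 \le \mathfrak g$.

\emph{A Hecke operator.} Away from the cusps, each projection maps the fundamental group of the normalization of $C$ onto a subgroup of index at most $\mathfrak g$ in $\Gamma(p)$. By strong approximation, such a subgroup surjects onto $\SL_2(\Z/\ell^2)$ for all but at most $\log_2 \mathfrak g$ primes $\ell \ne p$. Choose $\ell \ll (\log p)^2$ for which both subgroups do. Since $b_f(\ell)^2 - b_f(\ell^2) = \ell + 1$, we have $b_f(\ell)^2 + b_f(\ell^2)^2 \ge 1$ for all $f$. So there is $n \in \{\ell, \ell^2\}$ with $\|b(n)s\|^2 \ge \frac12\|s\|^2$. Put $T := \Gamma_{n,1}$. By the choice of $\ell$, for every conjugate $C'$ of $C$ the composite correspondences $T \circ C'$ and $C' \circ T$ have irreducible support.

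Let $\mathbf C$ be the sum of the $k$ distinct conjugates of $C$. By Lemma~\ref{lem:average}, $T \circ \mathbf C$ and $\mathbf C \circ T$ both have class $k\, b(n) s$. Summing \eqref{eq:weil} over the four components of $Y \times Y$, we find that their intersection number is at most
\[
k^2 \bigl(2\psi(n)^2 m_1m_2 - D\|s\|^2\bigr).
\]
If this is non-negative, the proposition holds. Otherwise the two divisors share a component. Then there are conjugates $C', C''$ for which $T \circ C'$ and $C'' \circ T$ have the same support. We show that $C$ is a Hecke curve in that case.

\emph{Branch points.} Regard a curve as a multivalued function of the first coordinate. Let $R(\cdot)$ be the finite set of non-cuspidal points at which one of its branches is ramified or tends to a cusp. The branches of $T$ are local isomorphisms away from the cusps, and they take cusps to cusps. Hence $R(T \circ C') = R(C')$, and, as $T$ is symmetric, $R(C'' \circ T) = T(R(C''))$. So $R(C') = T(R(C''))$.

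The sets $R(C')$ and $R(C'')$ have the same size, and $T$ defines a regular graph on the non-cuspidal points. Counting edges gives $T(R(C')) \subset R(C'')$. Thus $R(C') \cup R(C'')$ is finite and stable under $T$. It is empty, because $j(n^i\tau) \to \infty$ as $i \to \infty$. So $R(C)$ is empty, and by symmetry the same is true for the transpose of $C$.

The two projections of the normalization of $C$ therefore have the same preimage of the cusps and are \'etale elsewhere. On the universal cover they differ by an automorphism of the upper half-plane that commensurates $\Gamma(p)$. It comes from $\GL_2(\Q)^+$, so $C$ is a Hecke curve.
\end{proof}

\section{Heights and discs}\label{sec:heights}

We use integrable adelic line bundles and divisors \cite{Zhang}, with real coefficients. We work over a number field $K$ large enough for the objects at hand. Intersection numbers are divided by $[K:\Q]$, and $\sum_v$ has the weights $[K_v:\Q_v]/[K:\Q]$. For a section $\sigma$ of $\bar L$ on a surface,
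\begin{equation}\label{eq:induction}
\bar M \cdot \bar M' \cdot \bar L = \bar M \cdot \bar M' \cdot \operatorname{div}\sigma - \sum_v \int \log\|\sigma\|_v\, c_1(\bar M)\, c_1(\bar M'),
\end{equation}
and likewise on a curve \cite{CLT}. The Hodge index theorem says that $\bar M^2 \le 0$ if $\bar M$ has degree $0$ on an irreducible curve \cite{YZ}.

Let $\bar F$ be the pull-back by $j$ of $\mathcal O(1)$ with its canonical metrics. It is nef, it has height function $h$, and $\bar F^2 = 0$. It has a section $\mathbf 1$ with cuspidal divisor and $-\log\|\mathbf 1\|_v = \log^+|j|_v$. Put $\bar F_i := \pr_i^* \bar F$.

\subsection*{The twisted pairing}
For $x \in Y(\bar\Q)$ let $[x] \in J(\bar\Q) \otimes \Q$ be the class of $x$ minus a cusp on the same component. Let $t$ be a multiplier supported on $\cF$. Let $\bar B_t$ be the pull-back to $Y \times Y$ of the Poincar\'e bundle, with its canonical metrics, whose height function is $\langle t[x], [y] \rangle$. It is trivial where one coordinate is a cusp.

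\begin{lemma}\label{lem:pairing}
Let $C$ be a curve.
\begin{enumerate}
\item $B_t \cdot C = 2D\,(t, s(C))$ and $B_t^2 = -2D\|t\|^2$.
\item The measure $c_1(\bar B_t)^2$ is non-positive at every place.
\item At a finite place, $c_1(\bar B_t)^2$ and $c_1(\bar B_t|_C)$ vanish on the preimage, under either projection, of an open disc in $Y^{\mathrm{an}}$.
\item $\bar B_t^2 \cdot \bar F_i = -2D\,(\nu t, t)$ and $\bar B_t \cdot \bar F_i \cdot C = 2D\,(\nu t, s(C))$ for $i = 1, 2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\omega_k)$ be a union of orthonormal bases of the $V_f$, and put $t_k := t_f$ for $\omega_k \in V_f$. At an infinite place,
\begin{equation}\label{eq:curvature}
c_1(\bar B_t) = \frac{i}{2} \sum_k t_k \bigl(\omega_k(x) \wedge \bar\omega_k(y) + \omega_k(y) \wedge \bar\omega_k(x)\bigr).
\end{equation}
Its square is $-2\,|\sum_k t_k \omega_k(x) \bar\omega_k(y)|^2$. This gives (a), and (b) at infinity.

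No $f \in \cF$ is a twist of Steinberg at $p$. So the quotient of $J$ attached to $\cF$ has good reduction everywhere once $K$ is large \cite{Carayol}. Take a semistable model of $Y$ on which the map to this abelian scheme extends. At a finite place, $\bar B_t$ comes from a line bundle on the square of this model. On a component $Z_1 \times Z_2$ of the special fiber it has degree $0$ on both rulings, so its square is non-positive. This proves (b). An open disc reduces to a single point of the abelian scheme, and the Poincar\'e bundle is numerically trivial when one variable is fixed. This proves (c).

For (d), by symmetry take $i = 2$. If the second coordinate of $C$ is a fixed cusp, both sides of the second formula vanish. Otherwise apply \eqref{eq:induction} to $\mathbf 1$. Its divisor contributes nothing. Neither do the finite places, by (c), since the Tate curve shows that $\{|j|_v > 1\}$ is a disjoint union of open discs. The first formula now follows from \eqref{eq:curvature} by integrating over $x$. The second number is the average, over the Galois conjugates $C'$ of $C$, of
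\[
2 \operatorname{Re} \sum_k t_k\, \frac{i}{2} \int_Y \log^+|j|\; S_{C'}\omega_k \wedge \bar\omega_k .
\]
This is unchanged when $C'$ is moved by $G$. By Lemma~\ref{lem:average} we may replace $S_{C'}$ by $s(C)$.
\end{proof}

\subsection*{A disc at each place}
Let $x \in Y(K)$ be a non-CM point, and put $R_v := \min(|j(x)|_v, |j(x) - 1728|_v)$. Define $r_v$ as follows. For finite $v \nmid 6p$, put $r_v := R_v$. For $v$ over $\ell \in \{2,3,p\}$, let $r_v/R_v$ be the largest power of $\ell$ not exceeding $p^{-10}$. For infinite $v$, put $r_v := p^{-10}R_v$.

The cover $j$ is \'etale over $|j - j(x)|_v < R_v$, and it splits over $|j - j(x)|_v < r_v$. This is clear at infinity. For $v \nmid 6p$ it holds because the cover has good reduction and is tame along three disjoint sections. For $v \mid 6p$ we use the theorem of Dwork and Robba \cite[Theorem~3.1]{DR}: an algebraic cover of degree $D$ that is \'etale over an $\ell$-adic open disc of radius $R$ splits over the concentric disc of radius $R/(D\ell^{1/(\ell-1)})$.

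Let $\sg_{x,v}$ be $\log(r_v/|j - j(x)|_v)$ on the sheet through $x$, and $0$ elsewhere. These Green functions make $x$ into a semipositive adelic divisor $\bar x$. Its curvature is a probability measure on the boundary of the sheet. Its height at $x$ is $-\rho_x$, where, by the product formula,
\begin{equation}\label{eq:rho}
\rho_x := -\sum_v \log r_v = h(x) + O(\log p).
\end{equation}
At a finite place $c_1(\bar F)$ lies over the Gauss point, so it has no mass on the sheet. At an infinite place,
\begin{equation}\label{eq:small-disc}
\int \sg_{x,v}\, c_1(\bar F) \ll p^{-10}, \qquad \int \sg_{x,v} \sum_k |\omega_k|^2 \ll p^{-20}.
\end{equation}
For the first bound, $c_1(\bar F)$ is the pull-back of normalized arc length on $|j| = 1$, and $R_v \ll 1$ if the disc meets this circle. For the second, $\sum |\omega_k|^2$ is at most the Bergman measure of the sheet of radius $R_v$.

\subsection*{The divisor of a pair}
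Let $u_1, u_2$ be positive integers, and put $u := \sqrt{u_1u_2}$. Let $z = (x,y)$ be a pair of non-CM points, and write $\bar x, \bar y$ also for their pull-backs by $\pr_1, \pr_2$. The \emph{index} at $z$ of a power series $\sum c_{ab} (j_1 - j(x))^a (j_2 - j(y))^b$ is the least value of $au_1 + bu_2$ with $c_{ab} \ne 0$. It is a valuation, so it extends linearly to divisors.

On the normalization of a curve $C$, let $\bar I_z$ be the adelic divisor with Green functions
\[
\min(\sg_{x,v}/u_1,\ \sg_{y,v}/u_2).
\]
If $\pr_1(C) = x$ this means $\bar I_z = \bar y/u_2$, and similarly if $\pr_2(C) = y$. It is integrable, because a maximum of semipositive Green functions is semipositive. Let $i_{C,z} := \deg I_z$. A branch of $C$ at $z$ on which the two coordinates vanish to orders $a_1, a_2$ has index $\min(a_2u_1, a_1u_2)$ and contributes $\min(a_1/u_1, a_2/u_2)$ to $i_{C,z}$. So the index of $C$ at $z$ is $u^2 i_{C,z}$.

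\begin{lemma}\label{lem:pair}
On $C$ we have
\[
\bar I_z^2 = -\Bigl(\frac{\rho_x}{u_1} + \frac{\rho_y}{u_2}\Bigr) i_{C,z} - \frac{\bar x \cdot \bar y \cdot C}{u^2}.
\]
If $z' \ne z$ has the same pair of $j$-invariants, then $\bar I_z \cdot \bar I_{z'} = 0$.
\end{lemma}

\begin{proof}
Suppose two adelic divisors have non-negative Green functions that are nowhere both positive. Then their intersection number is $0$: on the open set where the second function is positive, the first vanishes, and so does its curvature. This applies to $\bar I_z$ and $\bar I_{z'}$, because different sheets are disjoint.

If $\pr_1(C) = x$, then $i_{C,z} = 1/u_2$ and $\bar x \cdot \bar y \cdot C = -\rho_x$, and both sides of the formula are $-\rho_y/u_2^2$. The case $\pr_2(C) = y$ is the same. Otherwise the remark above gives $(\bar x/u_1 - \bar I_z) \cdot (\bar y/u_2 - \bar I_z) = 0$. The Green functions of $\bar I_z$ vanish on the support of $c_1(\bar x)$, and $I_z$ lies over $x$, so $\bar x \cdot \bar I_z = -\rho_x i_{C,z}$. Likewise $\bar y \cdot \bar I_z = -\rho_y i_{C,z}$. Expanding the product gives the formula.
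\end{proof}

\section{The inequality}\label{sec:inequality}

Let $w, P, Q$ be as in Theorem~\ref{thm:formula}, and choose $x_0, y_0 \in Y(\bar\Q)$ over $P, Q$. The set
\[
\Sigma := \{(gx_0,\ g\alpha y_0) : g \in G,\ \alpha \in H\}
\]
has $2(p+1)D$ elements. Averaging over $H$ kills the $f$-part of $J$ for $f \in \cF^-$, and pull-back from $X$ multiplies the N\'eron--Tate pairing by $\#H$. So for $t$ supported on $\cF$,
\begin{equation}\label{eq:mean}
\frac{1}{\#\Sigma} \sum_{z \in \Sigma} h_{\bar B_t}(z) = \frac{2\sqrt{h(P)h(Q)}}{D} \sum_{f \in \cF^+} t_f\, e_f(P,Q).
\end{equation}

Let $u_1 \ge h(P)$ and $u_2 \ge h(Q)$ be integers, and put $\bar A := \bar F_1/u_1 + \bar F_2/u_2$. Its height at each point of $\Sigma$ is $h_A := h(P)/u_1 + h(Q)/u_2 \le 2$. For a curve $C$ put
\[
\delta_C := \frac{m_1}{u_1} + \frac{m_2}{u_2}, \qquad \beta_C := \frac{B_t \cdot C}{A \cdot C} = \frac{4\,(t, s(C))}{\delta_C}.
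\]
Here $A \cdot C = D\delta_C/2$ and $\sqrt{m_1m_2} \le u\delta_C/2$.

A \emph{divisor of height at most $c$} is a $\Q$-divisor $\cC = \sum k_C C = N^{-1} \operatorname{div}\sigma$, where $\sigma$ is a section of $NA$ that on each of the four components of $Y \times Y$ is non-zero and satisfies $\sum_v \log\sup\|\sigma\|_v \le Nc$. From $A^2 = 2D^2/u^2$ we get
\begin{equation}\label{eq:degree}
\sum_C k_C \delta_C = 4D/u^2 .
\end{equation}
The classes of the components enter through
\[
\Lambda(t) := \sum_C \frac{k_C}{\delta_C}\, \bigl|(t, s(C))\, (\nu t, s(C))\bigr| .
\]

\begin{proposition}\label{prop:inequality}
Let $\cC$ have height at most $c \in [0,1]$ and index at least $\iota \ge 1/p$ at every point of $\Sigma$. Let $t$ be supported on $\cF$, with $\|t\| \le 1$. For $z \in \Sigma$ let $\Delta_z$ be the minimum of $|h_{\bar B_t}(z) - h_A\beta_C|$ over the components $C$ of $\cC$ through $z$. Then
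\[
\frac{p}{u\, \#\Sigma} \sum_{z \in \Sigma} \Delta_z \ll \biggl( \frac{p}{\iota} \Bigl(1 + \frac{1}{\iota}\Bigr) \Bigl(c + \frac{\Lambda(t) + p^\eps}{w}\Bigr) \biggr)^{1/2} + \frac{p^{1+\eps}}{w}.
\]
\end{proposition}

\begin{proof}
Write $\bar B := \bar B_t$. Let $\iota_z \ge \iota$ be the index of $\cC$ at $z$, so that $\sum_C k_C i_{C,z} = \iota_z/u^2$. Let $\xi > 0$. For each component $C$ put $\xi_{C,z} := \pm \xi\iota/\iota_z$, with the sign of $h_{\bar B}(z) - h_A\beta_C$, and
\[
\gamma_C := \frac{1}{A \cdot C} \sum_z \xi_{C,z}\, i_{C,z}.
\]
If $\pr_i$ is non-constant on $C$, then $\sum_z I_z$ is bounded by $1/u_i$ times a fiber of $j \circ \pr_i$. Hence $\sum_z i_{C,z} \le A \cdot C$ and $|\gamma_C| \le \xi$. Also $|\beta_C| \le 2u$ by \eqref{eq:trivial}.

The class $\bar B - (\beta_C + \gamma_C)\bar A + \sum_z \xi_{C,z} \bar I_z$ has degree $0$ on $C$, so its square is non-positive. We have $\bar A^2 \cdot C \ge 0$, and the $\bar I_z$ are orthogonal. Thus, on $C$,
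\begin{equation}\label{eq:hodge}
2\sum_z \xi_{C,z} \bigl(\bar B - (\beta_C + \gamma_C)\bar A\bigr) \cdot \bar I_z \le -\bar B^2 + 2(\beta_C + \gamma_C)\, \bar B \cdot \bar A - \sum_z \xi_{C,z}^2\, \bar I_z^2 .
\end{equation}
We multiply by $k_C$, sum over $C$, and estimate each term.

\emph{The left side.} By Lemma~\ref{lem:pairing}(c), the curvatures of $\bar B$ and $\bar A$ meet the Green functions of $\bar I_z$ only at infinity. There $|c_1(\bar B|_C)| \le \max|t_f| \cdot (\pr_1^* + \pr_2^*) \sum |\omega_k|^2$ by \eqref{eq:curvature}, and $\max|t_f| \ll p$. So \eqref{eq:small-disc} gives
\[
\bigl(\bar B - (\beta_C + \gamma_C)\bar A\bigr) \cdot \bar I_z = i_{C,z} \bigl(h_{\bar B}(z) - h_A\beta_C - h_A\gamma_C\bigr) + O\bigl(p^{-10}\delta_C (u + \xi)\bigr).
\]
By the choice of signs and \eqref{eq:degree}, the sum of the left sides is at least
\[
\frac{2\xi\iota}{u^2} \sum_z \Delta_z - O\Bigl( \frac{\xi\, \#\Sigma}{u^2} \bigl(\xi\iota + p^{-7}(u + \xi)\bigr) \Bigr).
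\]

\emph{The first term on the right.} By \eqref{eq:induction}, Lemma~\ref{lem:pairing} and Lemma~\ref{lem:nu},
\[
-\bar B^2 \cdot \cC \le -\bar B^2 \cdot \bar A - cB^2 \ll D\, (p^\eps/w + c).
\]

\emph{The second term.} By Lemma~\ref{lem:pairing}(d), $|\bar B \cdot \bar A \cdot C| \le 4D\, |(\nu t, s(C))|/w$. So the part with $\beta_C$ is $O(D\Lambda(t)/w)$. By \eqref{eq:trivial} we also have $|\bar B \cdot \bar A \cdot C| \ll p^\eps u\, (A \cdot C)/w$. So the part with $\gamma_C$ is $O(p^\eps \xi\iota\, \#\Sigma/(uw))$.

\emph{The third term.} The measure $c_1(\bar x)c_1(\bar y)$ is a probability measure at each place, so \eqref{eq:induction} gives
\[
\bar x \cdot \bar y \cdot \cC \le \bar x \cdot \bar y \cdot \bar A + c = \frac{\bar x \cdot \bar F}{u_1} + \frac{\bar y \cdot \bar F}{u_2} + c \ll 1 .
\]
The number $\xi_{C,z}^2$ does not depend on $C$. By Lemma~\ref{lem:pair} and \eqref{eq:rho}, the third term is at most $O(\xi^2 (1 + \iota)\, \#\Sigma/u^2)$.

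Put $\xi = \theta u$, divide by $\theta\iota\, \#\Sigma$, and use $D/\#\Sigma \le 1/p$. We get
\[
\frac{1}{u\, \#\Sigma} \sum_z \Delta_z \ll \frac{1}{p\iota\theta} \Bigl(c + \frac{\Lambda(t) + p^\eps}{w}\Bigr) + \theta\Bigl(1 + \frac{1}{\iota}\Bigr) + \frac{p^\eps}{w}.
\]
Now choose $\theta$ so that the first two terms are equal.
\end{proof}

\section{Two divisors}\label{sec:two}

We prove Theorem~\ref{thm:formula}. Put $\eta := p^{1/2}w^{-1/3}$, so that $p^{-1/6} \le \eta \le 1$, and $n := n(P,Q)$. Regard $e := e(P,Q)$ and $e^0 := e^0(P,Q)$ as multipliers supported on $\cF^+$. We must show that $\|e - e^0\| \ll p^\eps\eta$.

If $n = \infty$, no Hecke curve meets $\Sigma$. Otherwise there is exactly one $g_0$ with $(x_0, y_0) \in \Gamma_{n,g_0}$, and $P, Q$ are linked if and only if $g_0 \in H$. The only Hecke curve through $(gx_0, g\alpha y_0)$ is then a component of $\Gamma_{n,\, g\alpha g_0 g^{-1}}$.

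\subsection*{The modular polynomial}
Suppose that $n \le \eta^{-2}$. By \cite{Pazuki}, $|h(P) - h(Q)| \ll \log 2n$. Take $u_1 = u_2 = \lceil \max(h(P), h(Q)) \rceil$. The modular polynomial $\Phi_n(j_1, j_2)$ is a section of $u\psi(n)A$ with divisor $\sum_{g \in G} \Gamma_{n,g}$. Its coefficients are integers of logarithmic size $O(\psi(n)\log 2n)$ \cite{Cohen}. So it gives a divisor $\cC$ with $k_C = 1/(u\psi(n))$, with $c \ll p^\eps/w$ and with $\iota = 1/\psi(n)$.

Let $t$ be supported on $\cF^+$, with $\|t\| \le 1$. Each representation of $G$ occurs $O(p)$ times among the $V_f$, so orthogonality of characters gives
\[
\sum_{g \in G} \Bigl( \frac{1}{D} \sum_f t_f\, b_f(n) \chi_f(g) \Bigr)^2 \ll \frac{p}{D} \sum_f t_f^2\, b_f(n)^2 \ll \psi(n)^2 .
\]
The same holds for $\nu t$, up to a factor $p^\eps$. As $k_C/\delta_C = 1/(2\psi(n)^2)$, formula \eqref{eq:hecke} and Cauchy--Schwarz give $\Lambda(t) \ll p^\eps$. So the right side of Proposition~\ref{prop:inequality} is $\ll p^\eps n (p/w)^{1/2}$. Since $n \le \eta^{-2}$ and $w \le p^2$, this is $\ll p^\eps\eta$.

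Exactly one component $C$ passes through each $z \in \Sigma$. By \eqref{eq:hecke}, the mean of $h_A\beta_C$ over $\Sigma$ is
\[
\frac{h(P) + h(Q)}{D} \sum_f t_f\, \frac{b_f(n)}{\psi(n)}\, \varphi_f, \qquad \varphi_f := \frac{1}{\#H} \sum_{\alpha \in H} \chi_f(\alpha g_0) \quad (f \in \cF^+).
\]
Compare this with \eqref{eq:mean}. The ratio of $h(P) + h(Q)$ to $2\sqrt{h(P)h(Q)}$ is $1 + O(1/p)$. Taking the supremum over $t$, we obtain
\[
\|e - \varphi\, b(n)/\psi(n)\| \ll p^\eps\eta .
\]

If $g_0 \in H$, then $\varphi_f = \dim V_f^H = 1$, and we are done. Suppose that $g_0 \notin H$. An element of $H$ of order greater than $2$ has the non-split torus as its centralizer. So $H \cap g_0Hg_0^{-1}$ has exponent at most $2$, and hence order at most $4$. Plancherel's formula for the uniform measure on $Hg_0H$ then gives
\[
\sum_{f \in \cF^+} \varphi_f^2 \le \frac{2D}{\#(Hg_0H)} \ll p .
\]
Thus $\|\varphi\| \ll p^{-1/2}$, and $\|e\| \ll p^\eps\eta$.

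\subsection*{The box principle}
Suppose now that $\eta^{-2} < n \le \infty$. Then $\|e^0\| \ll p^\eps\eta$, so it is enough to bound $\|e\|$. Take $u_1 = \lceil h(P) \rceil$, $u_2 = \lceil h(Q) \rceil$ and $\iota := pw^{-1/3} \ge 1$.

\begin{lemma}\label{lem:box}
There is a divisor of height at most $c \ll p/w$ with index at least $\iota$ at every point of $\Sigma$.
\end{lemma}

\begin{proof}
Work on one component of $Y \times Y$, fix $c \in (0,1]$, and let $N \to \infty$ through multiples of $u_1u_2$. The space of sections of $NA$ has dimension $r \sim N^2D^2/(4u^2)$. The bundle $A$ is ample, $\bar A$ is nef, and $\bar A^3 = 0$. By the arithmetic Hilbert--Samuel theorem \cite{Zhang} and Minkowski's theorem, at least $\exp([K:\Q](Ncr - o(N^3)))$ sections have norm at most $1$ at the finite places and at most $\frac12 e^{Nc}$ at the infinite places.

Divide each section by the appropriate power of $\mathbf 1$ and expand it at $z = (x,y) \in \Sigma$. The norm of $\mathbf 1$ is constant on the discs of Section~\ref{sec:heights} at the finite places, and varies by a bounded factor at infinity. So Cauchy's inequality bounds the coefficient $c_{ab}$ at every place, and the logarithms of these bounds have sum $a\rho_x + b\rho_y + O(N)$. By \eqref{eq:rho} this is $O(N\iota)$ when $au_1 + bu_2 < N\iota$. Each such coefficient therefore takes at most $\exp([K:\Q]\, O(N\iota))$ values.

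There are $O(\#\Sigma\, N^2\iota^2/u^2) = O(r\iota^2/p^2)$ such coefficients. If $c$ is a large enough constant times $\iota^3/p^2 = p/w$, two of our sections have all of them in common. Their difference is the section we need.
\end{proof}

Let $\cC$ be this divisor. We choose $t$ after $\cC$. For $m \le p^2$ prime to $p$, put
\[
\kappa_m := \frac{u_1 + u_2}{4D} \sum_{C \subset \Gamma_{m,1}} k_C .
\]
By \eqref{eq:degree}, $\sum \kappa_m \psi(m) \le 1$. Fix a small $\kappa > 0$, and let $\mathcal V$ be the set of integers $m/k^2$ with $\kappa_m > p^{-2+2\kappa}$ and $k^2 \mid m$. The sum of its elements is at most $2p^{2-2\kappa} \le p^{2-\kappa}$. We may assume that $e \ne 0$. Lemma~\ref{lem:cancel}, applied to $e$ and followed by a rescaling, gives $t$ supported on $\cF$ with
\begin{equation}\label{eq:t}
\|t\| = 1, \qquad \sum_{f \in \cF^+} t_f e_f \gg p^{2-\eps}\|e\|, \qquad (t, b(m)) = 0 \ \text{ if } \kappa_m > p^{-2+2\kappa}.
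\end{equation}

\emph{The bound for $\Lambda(t)$.} By \eqref{eq:hecke}, the components of the $\Gamma_{m,1}$ with $m \le p^2$ contribute at most
\[
D \sum_m \frac{\kappa_m}{m}\, \bigl|(t, b(m))\, (\nu t, b(m))\bigr| \ll p^{1+2\kappa+\eps},
\]
by \eqref{eq:t} and \eqref{eq:sieve}. Every other component has $\|s(C)\|^2 \ll p^{-2+\eps} m_1m_2$. This follows from Proposition~\ref{prop:negative} if it is not a Hecke curve, from \eqref{eq:hecke} if it lies in $\Gamma_{m,1}$ with $m > p^2$, and from \eqref{eq:hecke-small} otherwise. These components contribute $\ll p^{-2+\eps} u^2 \sum k_C\delta_C \ll p^{1+\eps}$. As $\kappa$ is arbitrarily small, $\Lambda(t) \ll p^{1+\eps}$. The right side of Proposition~\ref{prop:inequality} is therefore
\[
\ll p^\eps \bigl(p^2/(\iota w)\bigr)^{1/2} = p^\eps\eta .
\]

\emph{The components through $\Sigma$.} Let $C$ pass through $z \in \Sigma$. If $C$ is not a Hecke curve, then $|\beta_C| \ll u\, p^{-3/2+\eps}$ by Proposition~\ref{prop:negative}. If $C \subset \Gamma_{n,g}$, then \eqref{eq:hecke} gives $|\beta_C| \ll u\, n^{-1/2+\eps}/p$ for $g \ne 1$, and $|\beta_C| \ll u\, n^{-1/2+\eps}$ for $g = 1$. The case $g = 1$ requires $\alpha g_0 = 1$, so it occurs for a proportion at most $1/\#H$ of the points $z$. Since $|h_{\bar B_t}(z)| \le \Delta_z + 2\max_{C \ni z}|\beta_C|$, we find
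\[
\frac{p}{u\, \#\Sigma} \sum_z |h_{\bar B_t}(z)| \ll p^\eps\eta + p^{-1/2+\eps} + n^{-1/2+\eps} \ll p^\eps\eta .
\]
By \eqref{eq:mean} and \eqref{eq:t} the left side is $\gg p^{-\eps}\|e\|$. This proves Theorem~\ref{thm:formula}. \qed

\section{The rank}\label{sec:rank}

If $f \in \cF^+$ and $L'(f,1) \ne 0$, the abelian variety attached to $f$ has rank equal to its dimension. This is the theorem of Gross--Zagier and Kolyvagin--Logachev, as stated in \cite[Proposition~7.1]{DLF}. The $f$-eigenspace of $\operatorname{Jac}(X)(\Q) \otimes \R$ is then a line. Put $E_1(x) := \int_1^\infty e^{-xy}\, dy/y > 0$.

\begin{lemma}\label{lem:moments}
We have $\sum_{f \in \cF^+} \varpi_f L'(f,1)^2 \ll p^\eps$, and for $m < p$,
\[
\sum_{f \in \cF^+} \varpi_f L'(f,1)\, a_f(m) = 2E_1(2\pi m/p) + O(p^{-1/2+\eps}\sqrt m).
\]
\end{lemma}

\begin{proof}
The functional equation gives $L'(f,1) = 2\sum_{p \nmid n} \lambda_f(n)\, n^{-1/2} E_1(2\pi n/p)$. The terms with $n > p^{1+\eps}$ are negligible, and $E_1(2\pi n/p) \ll \log p$. Apply Lemma~\ref{lem:petersson} term by term. In the first sum the diagonal and the error are both $O(p^\eps)$. In the second the error is $\ll p^\eps \sqrt m\, (p^{-1/2} + \sqrt m/p)$.
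\end{proof}

\subsection*{Isogenies between points of small degree}

\begin{lemma}\label{lem:no-p}
If $P, Q \in X(\bar\Q)$ are non-CM points of degree at most $p^{1/60}$, then $n(P,Q)$ is infinite or prime to $p$.
\end{lemma}

\begin{proof}
Suppose that $p \mid n(P,Q)$, and let $E$ be a model over $\Q(P,Q)$ of the curve at $P$. The kernel of the cyclic isogeny is unique, so it is Galois-stable, and so is its subgroup of order $p$. The stabilizer in $H$ of a line has order $2$. Hence there is a finite extension of $\Q_p$, of ramification index at most $12p^{1/30} < p - 1$, over which $E$ is semistable and Galois acts on $E[p]$ by scalars.

If the reduction is ordinary or multiplicative, the two characters of inertia are the trivial one and the cyclotomic one, and they are distinct. If it is supersingular, the quotient of $E$ by a non-canonical subgroup of order $p$ has Hasse invariant of valuation in $(0, 1/(p+1)]$, where $p$ has valuation $1$ \cite[Theorem~3.3]{Buzzard}. This needs ramification index at least $p + 1$. Both cases are impossible.
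\end{proof}

The next lemma is Elkies's construction of a central curve in an isogeny class \cite{Elkies}.

\begin{lemma}\label{lem:central}
Let $P \in X(\bar\Q)$ be a non-CM point of degree at most $p$ with $h(P) \ge p$. There is $P^*$ linked to $P$ and defined over $\Q(P)$, with $h(P^*) \ge h(P)/2$, such that $n(P', P'')$ is squarefree for any two linked conjugates $P', P''$ of $P^*$.
\end{lemma}

\begin{proof}
The points linked to $P$ correspond to the cyclic subgroups of its curve of order prime to $p$. They form the restricted product of the vertex sets of the $\ell$-isogeny trees, $\ell \ne p$. The stabilizer of this set in $\Gal(\bar\Q/\Q)$ acts on each tree. The orbit of $P$ is finite, so its center in each tree, a vertex or an edge, is stable. Let $P^*$ have as its $\ell$-th coordinate the vertex of the center nearest to $P$. Then the stabilizer of $P$ fixes $P^*$, and a conjugate of $P^*$ linked to $P^*$ is at distance at most $1$ from it in each tree. By the isogeny theorem \cite[Th\'eor\`eme~1.4]{GR}, $n(P, P^*)$ is bounded by a fixed power of $h(P)$. So $|h(P^*) - h(P)| \ll \log h(P)$ by \cite{Pazuki}.
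\end{proof}

\subsection*{The end of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Write $\eps_0$ for the $\eps$ of the statement. We may assume that $\eps_0 \le 1/10$, so that $w := \frac12 d^{24}p^{3/2+\eps_0}$ lies between $p^{3/2}$ and $p^2$. Put $\eta := p^{1/2}w^{-1/3}$. Suppose that $P$ and $Q$ satisfy the hypotheses and are not equivalent. Replace them by the points of Lemma~\ref{lem:central}, which have height at least $w$. By Lemma~\ref{lem:no-p}, Theorem~\ref{thm:formula} applies to every pair of their conjugates.

Let $\mathbf e(P,Q)$ be the sum of $e(P',Q')$ over the conjugates $P'$ of $P$ and $Q'$ of $Q$. Conjugates have equal heights, so $\mathbf e_f(P,Q)$ is the normalized pairing of the traces of $P_f$ and $Q_f$. These traces are rational. Hence
\begin{equation}\label{eq:parallel}
\mathbf e_f(P,Q)^2 = \mathbf e_f(P,P)\, \mathbf e_f(Q,Q) \quad \text{if } L'(f,1) \ne 0 .
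\end{equation}

Let $M_f(P)$ be the sum of $a_f(n)/\psi(n)$ over the ordered pairs of linked conjugates $P', P''$ of $P$ with $n := n(P',P'') \le p^{1/3}$. At least one term has $n = 1$, and $|M_f(P)| \le d^2$. All these $n$ are squarefree, so $a_f(n) = b_f(n)$. Linked pairs with larger $n$ have $\|e^0\| \ll p^{-1/6+\eps} \ll p^\eps\eta$. By Theorem~\ref{thm:formula}, the three multipliers
\[
\mathbf e(P,Q), \qquad \mathbf e(P,P) - M(P), \qquad \mathbf e(Q,Q) - M(Q)
\]
on $\cF^+$ have norm $\ll d^2p^\eps\eta$. So outside a set $\mathcal B$ of $O(p^{2+\eps}\eta)$ forms, all three are at most $d^2\eta^{1/2}$ in absolute value. For $f \notin \mathcal B$ with $L'(f,1) \ne 0$, equation \eqref{eq:parallel} gives $|M_f(P)M_f(Q)| \ll d^4\eta^{1/2}$. On $\mathcal B$ we use $|M_f(P)M_f(Q)| \le d^4$ and $\sum_{\mathcal B} \varpi_f \ll p^\eps\eta$. By Cauchy--Schwarz and Lemma~\ref{lem:moments},
\[
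\mathcal S := \sum_{f \in \cF^+} \varpi_f L'(f,1)\, M_f(P) M_f(Q) \ll p^\eps d^4 \eta^{1/2}.
\]

On the other hand, expand the product with $a_f(n)a_f(n') = \sum_{k \mid (n,n')} k\, a_f(nn'/k^2)$. All coefficients are positive, and $nn' < p$. In Lemma~\ref{lem:moments} every main term is positive, and we keep one with $n = n' = 1$. Each of the at most $d^4$ products gives an error $O(p^{-1/2+\eps})$. So
\[
\mathcal S \ge 2E_1(2\pi/p) - O(d^4p^{-1/2+\eps}) \ge 1 .
\]
Comparing the two bounds gives $w \ll d^{24}p^{3/2+\eps}$ for every $\eps > 0$. For $\eps < \eps_0$ and $p$ large, this contradicts the definition of $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $d := p^{1/60}$, and let $q \ge p$ be prime. A non-CM point of degree at most $d$ on $\Xns(pq)$ comes from an elliptic curve over its residue field with image in $\Nns(pq)$. Let $h$ be its height. Furio's form of the surjectivity theorem \cite[Theorem~5.1]{Furio}, which rests on \cite{GR}, gives
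\[
pq \ll d\, \bigl(h + \log(dpq)\bigr).
\]
Hence $h \gg p^{2-1/60}$. For large $p$ this exceeds $d^{24}p^{3/2+1/20} = p^{2-1/20}$. The images in $X$ of any two such points are therefore equivalent, by Theorem~\ref{thm:prime}.
\end{proof}

\end{document}
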